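\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\cd}{cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbC}{\mathbb{C}}
\newcommand{\dbA}{\mathbb{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finitely generated absolute Galois groups]{Finitely generated absolute Galois groups \\ are finitely presented}
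\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field whose absolute Galois group is topologically generated by $d$ elements.
We prove that this group has a profinite presentation with $d$ generators and at most $3d(d+1)/2$ relations.
Hence all absolute Galois groups are coherent.
Moreover, the group is of type $\mathrm{FP}_\infty$, and its cohomological dimension is at most $d+1$ unless $K$ is formally real.
The proof applies Kummer theory to all open subgroups at once, and it goes through a local-global principle for Galois cohomology.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $K$ be a field with separable closure $K_s$ and absolute Galois group $G_K=\Gal(K_s/K)$.
It is not known which profinite groups are of the form $G_K$, even among the (topologically) finitely generated ones.
The best known restrictions, such as the Artin-Schreier theorem, Hilbert 90 and the Norm Residue Theorem, concern one prime at a time.
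They are therefore most effective for pro-$p$ groups.

For instance, suppose that $G_K$ is a pro-$p$ group with $d$ generators.
By the Merkurjev-Suslin theorem \cite{ms}, $H^2(G_K,\F_p)$ is spanned by cup-products, so that $G_K$ is finitely presented.
For $p$ odd it has at most $\binom d2$ defining relations, and the Norm Residue Theorem gives $\cd(G_K)\leq d$ (see \cite[Prop.~4.1]{cq:bk}).
These bounds are attained by the $p$-adic analytic Galois groups, and C.~Quadrelli showed in \cite{cq:smooth} that the structure of the latter is forced by Kummer theory alone, provided that it is imposed on all subgroups.

Recall that a profinite group is {\sl finitely presented} if it is the quotient of a finitely generated free profinite group by the closed normal subgroup generated by finitely many elements.
It is {\sl of type $\mathrm{FP}_\infty$} if the trivial module $\hat\Z$ has a resolution by finitely generated free modules over the completed group ring.
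The following question goes back, to our knowledge, to M.~Jarden (see \cite{jarden}):
\begin{quote}
{\sl Is every finitely generated absolute Galois group finitely presented?}
\end{quote}
Besides pro-$p$ groups, the answer is known to be positive for projective groups (see \cite{lubotzky}) and for $p$-adic fields (see \cite{jw} for explicit presentations when $p$ is odd).

By a criterion of A.~Lubotzky \cite{lubotzky}, what is needed is a bound $\dim H^2(G_K,M)\leq C\dim M$, with a single constant $C$ for all primes $p$ and all finite $G_K$-modules $M$ over $\F_p$.
The pro-$p$ case does not provide such a bound, since the Sylow subgroups of a finitely generated profinite group need not be finitely generated.
Moreover, for a permutation module the Merkurjev-Suslin theorem gives only an estimate which is quadratic in $\dim M$, and for a general module one has to pass to an extension of $K$ whose degree may be far larger than $\dim M$.
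We answer the question for all fields.

\begin{thm}\label{thm:intro}
Let $K$ be a field such that $G_K$ is generated by $d\geq1$ elements.
\begin{itemize}
\item[(i)] $G_K$ has a profinite presentation with $d$ generators and at most $3d(d+1)/2$ relations.
\item[(ii)] $G_K$ is of type $\mathrm{FP}_\infty$.
\item[(iii)] If $K$ is not formally real, then $\cd(G_K)\leq d+1$.
\end{itemize}
\end{thm}

Closed subgroups of absolute Galois groups are again absolute Galois groups.
Thus, by (i), the absolute Galois group of an arbitrary field is {\sl coherent}, i.e., all its finitely generated closed subgroups are finitely presented.
The bound in (i) has the right order of magnitude, and the bound in (iii) is attained for every $d\geq2$ (see Example~\ref{ex:sharp}).
Theorem~\ref{thm:intro} is deduced from a statement about a single prime, which says that a linear bound on $H^1$ spreads to all degrees.

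\begin{thm}\label{thm:intro2}
Let $K$ be a field, let $p\neq\chr(K)$ be a prime, and let $\delta$ be a real number such that $\dim H^1(G_K,M)\leq\delta\dim M$ for all finite $G_K$-modules $M$ over $\F_p$.
Put $e=\dim K^\times/(K^\times)^p$, so that $e\leq\delta$.
Then for all such $M$ and all $n\geq2$ one has
\[
\dim H^n(G_K,M)\leq\left(\binom{e+n-1}{n}+\delta\binom{e+n-2}{n-1}\right)\dim M.
\]
If $p$ is odd or $K$ is not formally real, the constant may be replaced by $\binom en+\delta\binom e{n-1}$.
\end{thm}

The strategy resembles that of \cite{cq:smooth}: one applies Hilbert 90 not only to the given group but to suitably chosen open subgroups, and then one descends by a dimension count.
Unlike in \cite{cq:smooth}, we also need the addition of the field.
The proof has three steps.
First, a Steinberg symbol which factors through a finite quotient of the multiplicative group is a sum of continuous symbols (\S~\ref{sec:symbols}).
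Applied to all open subgroups, this gives a local-global principle for cohomology with arbitrary coefficients over $\F_p$ (\S~\ref{sec:lg}).
Second, a module over a decomposition group need not extend to $G_K$, but a large multiple of it does, after adding a summand of negligible dimension (\S~\ref{sec:modules}).
This transfers the bound on $H^1$ to the residue fields {\sl with the same constant}.
Third, an induction on the residue fields, in which the dimension of $K^\times/(K^\times)^p$ is shared among the places, yields the theorem (\S~\ref{sec:fg}).

The first step continues a long line of constructions of valuations from multiplicative data, by means of rigid elements \cite{aej,koe} and commuting pairs \cite{bt}.
Determining the class of a sum by intersecting several Steinberg relations is the method of J.~Koenigsmann and K.~Strommen \cite{ks}, and of J.~Min\'a\v c, N.D.~T\^an and N.X.~Tho \cite{mtt}, for Demushkin fields of rank 3.
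The use of infinitesimals, and the test for a finite intersection of valuation rings, are adapted from W.~Johnson's work on dp-finite fields \cite{johnson}.
The link between Hasse principles and finitely generated pro-$p$ Galois groups is due to I.~Efrat (see \cite{efrat:survey}).
The second step is modelled on L.~Moret-Bailly's theorem on totally split points \cite{mb}; allowing a bounded number of exceptional places is what makes it work for completions which are not locally compact.


\section{Kummer theory and completions}
\label{sec:kummer}

Throughout, $p$ is a prime and, unless stated otherwise, fields have characteristic different from $p$.
A {\sl $G_K$-module} is a discrete $G_K$-module which is a vector space over $\F_p$, and dimensions are taken over $\F_p$.
We write $H^n(K,M)$ for $H^n(G_K,M)$.
The {\sl transcendence degree} of a field is taken over its prime field.

By Hilbert 90 one has $H^1(K,\mu_p)\simeq K^\times/(K^\times)^p$; we denote the dimension of this space by $e(K)$.
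If $\mu_p\subseteq K$, we identify $\mu_p$ with $\F_p$.
In this case the cup-product induces an isomorphism
\begin{equation}\label{eq:MS}
K_2(K)/p\overset{\sim}{\longrightarrow}H^2(K,\F_p)
\end{equation}
by the Merkurjev-Suslin theorem \cite{ms}.

\begin{defin}\rm
For $n\geq0$ put
\[
b_n(K)=\sup_M\frac{\dim H^n(K,M)}{\dim M}\in[0,\infty],\qquad P_K(t)=\sum_{n\geq0}b_n(K)t^n,
\]
where $M$ runs through the non-zero finite $G_K$-modules.
For power series, $\preceq$ denotes the coefficientwise inequality.
\end{defin}

\begin{lem}\label{lem:b1}
Let $K$ be a field.
\begin{itemize}
\item[(i)] If $G_K$ is generated by $d$ elements, then $b_1(K)\leq d$.
\item[(ii)] If $G_{k}$ is a quotient of $G_K$ for some field $k$, then $b_1(k)\leq b_1(K)$.
\item[(iii)] If $L/K$ is finite and separable, then $e(L)\leq[L:K]\,b_1(K)$.
\end{itemize}
\end{lem}

\begin{proof}
A continuous 1-cocycle is determined by its values on a set of generators, whence (i).
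Inflation is injective in degree 1, whence (ii).
For (iii), apply Shapiro's lemma to the module induced by $\mu_p$ from $G_L$ to $G_K$.
\end{proof}

A {\sl place} $v$ of $K$ is an equivalence class of non-trivial absolute values $K\to\R_{\geq0}$, and $K_v$ denotes the completion.
By Krasner's lemma, $G_{K_v}$ is a closed subgroup of $G_K$, defined up to conjugation.
For $L/K$ finite and separable one has $L\otimes_KK_v=\prod_{w\mid v}L_w$.

\begin{lem}\label{lem:approx}
If $e(K)<\infty$, then $\sum_ve(K_v)\leq e(K)$, and the map $H^1(K,\mu_p)\to\prod_vH^1(K_v,\mu_p)$ is surjective.
\end{lem}

\begin{proof}
The subgroup $(K_v^\times)^p$ is open in $K_v^\times$.
By weak approximation, $K^\times/(K^\times)^p$ maps onto $\prod_{v\in S}K_v^\times/(K_v^\times)^p$ for every finite set $S$ of places.
Hence almost all factors are trivial, and both claims follow.
\end{proof}

For residue characteristic $p$ we use the following special case of a theorem of Efrat (cf. \cite{efrat:hens}; see also \cite[\S~6.2]{efrat:survey}).

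\begin{thm}\label{thm:efrat}
Let $E$ be a complete non-archimedean field of characteristic $0$ and residue characteristic $p$, with $\mu_p\subseteq E$ and $e(E)<\infty$.
Then either $E$ is a finite extension of $\Q_p$, or the maximal pro-$p$ quotient of $G_E$ is a free pro-$p$ group.
\end{thm}

\begin{prop}\label{prop:local}
Let $F$ be complete with respect to a non-trivial absolute value, with $b_1(F)<\infty$.
In the non-archimedean case, let $k$ be the residue field and $\Gamma$ the value group.
\begin{itemize}
\item[(i)] If $F$ is archimedean, then $P_F(t)=1$, unless $F=\R$ and $p=2$. In that case $e(F)=1$ and $P_F(t)\preceq(1-t)^{-1}$.
\item[(ii)] If $\chr(k)\neq p$ and $m=\dim\Gamma/p\Gamma$, then
\[
e(F)=m+e(k),\qquad b_1(k)\leq b_1(F),\qquad P_F(t)\preceq(1+t)^mP_k(t).
\]
\item[(iii)] If $\chr(k)=p$, then $b_n(F)=0$ for $n\geq3$. Moreover, either $b_2(F)=0$, or $b_2(F)\leq1$ and $e(F)\geq2$.
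\end{itemize}
\end{prop}

\begin{proof}
(i) The group $G_F$ has order at most 2, and the cohomology groups of a cyclic group are subquotients of the module.

(ii) The principal units are $p$-th powers, which gives the formula for $e(F)$; in particular $m$ is finite.
Let $J$ be the inertia group, so that $G_F/J\simeq G_k$.
Then $b_1(k)\leq b_1(F)$ by Lemma~\ref{lem:b1}.
The group $J$ has a closed normal subgroup $J_0$ of order prime to $p$ with $J/J_0\simeq\Z_p^m$ (cf. \cite[Ch.~5]{ep}).
Hence, for $M$ finite, $H^j(J,M)=H^j(\Z_p^m,M^{J_0})$ has dimension at most $\binom mj\dim M$.
The Hochschild-Serre spectral sequence yields
\[
\dim H^n(F,M)\leq\sum_{j}\dim H^{n-j}\left(k,H^j(J,M)\right)\leq\sum_{j\leq\min(m,n)}\binom mjb_{n-j}(k)\dim M.
\]

(iii) If $F$ is a finite extension of $\Q_p$, then $e(F)\geq2$ and $\cd_p(G_F)=2$.
By local duality $H^2(F,M)$ is dual to $\Hom_{G_F}(M,\mu_p)$, so that $b_2(F)\leq1$ (cf. \cite[Ch.~II, \S~5]{serre}).
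Otherwise, let $E$ be any finite extension of $F$ containing $\mu_p$.
By Lemma~\ref{lem:b1} and Theorem~\ref{thm:efrat}, all cup-products of elements of $H^1(E,\F_p)$ vanish, and so $H^2(E,\F_p)=0$ by \eqref{eq:MS}.
Passing to the limit, a Sylow pro-$p$ subgroup of $G_F$ is free, i.e., $\cd_p(G_F)\leq1$.
\end{proof}


\section{Steinberg symbols and V-topologies}
\label{sec:symbols}

\begin{defin}\rm
A {\sl symbol} on a field $F$ is a bimultiplicative map $s\colon F^\times\times F^\times\to\F_p$ such that $s(x,1-x)=0$ for all $x\neq0,1$.
Its {\sl radical} is the subgroup $T=\{x\mid s(x,F^\times)=0\}$, which contains $(F^\times)^p$, and its {\sl rank} is $\dim F^\times/T$.
\end{defin}

Every symbol satisfies $s(x,-x)=0$ and $s(x,y)=-s(y,x)$.
Expanding the relation $s(x/z,y/z)=0$ for $z=x+y$, one finds
\begin{equation}\label{eq:sum}
s(x+y,-y/x)=s(x,y)\qquad\text{whenever }x,\,y,\,x+y\neq0.
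\end{equation}

A {\sl V-topology} on a field is a non-discrete Hausdorff ring topology with the following property: for each neighbourhood $U$ of 0 there is a neighbourhood $U'$ of 0 such that $xy\in U'$ implies $x\in U$ or $y\in U$.
By a theorem of Kowalsky-D\"urbaum and Fleischer, the V-topologies are exactly the topologies induced by non-trivial absolute values or non-trivial Krull valuations (cf. \cite[App.~B]{ep} and \cite{pz}).

\begin{thm}\label{thm:symbols}
Every symbol of finite rank on a field $F$ is a finite sum of symbols of finite rank, each of which has a radical that is open in some V-topology of $F$.
\end{thm}

We fix some notation for the proof.
Let $s\neq0$ be a symbol of finite rank on $F$, with radical $T$.
The field $F$ is infinite, as $K_2$ of a finite field vanishes.
We write $V=F^\times/T$ additively, $[x]$ for the class of $x$, and $\la\ ,\ \ra$ for the non-degenerate pairing induced by $s$ on $V\neq0$.

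Let $(E,T_E)$ be an $|F|^+$-saturated elementary extension of $(F,T)$, in the language of rings with a predicate for $T$.
Since $V$ is finite, one has $E^\times/T_E=V$, and $\la[x],[y]\ra$ is a symbol on $E$.
In particular, \eqref{eq:sum} holds in $E$.
For a finite subset $C\subseteq F$ put
\[
N_C=\{x\in E\mid1+cx\in T_E\text{ for all }c\in C\},\qquad\text{and let}\qquad I=\bigcap_CN_C.
\]
Clearly $F\cdot I\subseteq I$ and $F\cap I=\{0\}$, and $[c+\epsilon]=[c]$ for all $c\in F^\times$ and $\epsilon\in I$.
We shall use repeatedly that $(c-1)/c$ runs through $F\smallsetminus\{0,1\}$ when $c$ does, so that the classes $[(c-1)/c]$ span $V$.

\begin{lem}\label{lem:I}
The set $I$ is a non-zero $F$-subspace of $E$.
\end{lem}

\begin{proof}
By saturation, to see that $I\neq\{0\}$ it is enough to find a non-zero element in each $N_C$.
The argument is that of \cite{turnwald} (see also \cite{bs}).
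We may assume that $0,1\in C$.
For $h$ large, choose $t_1,\ldots,t_h\in F$ with no vanishing non-empty subsum.
Colour $(c_1,\ldots,c_h)\in C^h$ with the class of $\sum c_it_i$ in $V$, using one further colour if this sum is 0.
By the Hales-Jewett theorem there are $x,y\in F$, with $y\neq0$, such that all $x+cy$, $c\in C$, have the same colour.
These elements are distinct, hence non-zero, and so $y/x\in N_C$.

Now let $\epsilon,\epsilon'\in I$, and put $z=1+\epsilon+\epsilon'$.
For every $c\in F\smallsetminus\{0,1\}$ one has
\[
z=(c+\epsilon)+(1-c+\epsilon'),
\]
and the two summands have classes $[c]$ and $[1-c]$.
If $z=0$, then $[(c-1)/c]=0$ for all $c$, which contradicts $V\neq0$.
So $z\neq0$, and \eqref{eq:sum} yields
\[
\la[z],[(c-1)/c]\ra=\la[c],[1-c]\ra=0
\]
for all $c$.
Hence $z\in T_E$.
Replacing $\epsilon,\epsilon'$ with $a\epsilon,a\epsilon'$, for $a\in F$, one obtains $\epsilon+\epsilon'\in I$.
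\end{proof}

Consequently, $R=\{y\in E\mid yI\subseteq I\}$ is a subring of $E$ containing $F$.
For $y\in E$, let $B(y)$ be the subspace of $V$ spanned by the classes $[1+\epsilon y]$ with $\epsilon\in I$ and $\epsilon y\neq-1$.
Observe that
\begin{equation}\label{eq:BV}
-1\in yI\quad\Longrightarrow\quad F\subseteq yI\quad\Longrightarrow\quad B(y)=V.
\end{equation}

\begin{lem}\label{lem:isotropic}
If the pairing vanishes identically on $B(y)$, then $y\in R$.
\end{lem}

\begin{proof}
By \eqref{eq:BV} one has $-1\notin yI$, so $\varphi(z)=[1+z]$ defines a map $\varphi\colon yI\to B(y)$.
Let $z,z'\in yI$ and $c\in F\smallsetminus\{0,1\}$.
The elements $c+z$ and $1-c+z'$ have classes $[c]+\varphi(z/c)$ and $[1-c]+\varphi(z'/(1-c))$, and their sum has class $\varphi(z+z')$.
As any two values of $\varphi$ are orthogonal, \eqref{eq:sum} reads
\[
\left\la\varphi(z+z'),[(c-1)/c]\right\ra=\left\la\varphi(z/c),[1-c]\right\ra+\left\la[c],\varphi(z'/(1-c))\right\ra.
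\]
Subtract from this identity its special cases $z'=0$ and $z=0$.
It follows that $\varphi(z+z')-\varphi(z)-\varphi(z')$ is orthogonal to every $[(c-1)/c]$, so that $\varphi$ is additive.
The group $yI$ is $p$-divisible, because $\chr(F)\neq p$, and therefore $\varphi=0$.
Thus $1+yI\subseteq T_E$, and since $yI$ is an $F$-subspace this means that $yI\subseteq I$.
\end{proof}

\begin{lem}\label{lem:orth}
Let $x\in E\smallsetminus F$.
The subspaces $B(1/(x-c))$, $c\in F$, are pairwise orthogonal.
Moreover, $1/(x-c)\in R$ for all but at most $\dim V$ elements $c\in F$.
\end{lem}

\begin{proof}
The space $B(1/(x-c))$ is spanned by the elements $[x-a]-[x-c]$ with $a\in c+I$ and $a\neq x$.
Let $c\neq c'$, and let $a\in c+I$ and $a'\in c'+I$ be different from $x$.
By Lemma~\ref{lem:I}, the sum $(x-a)+(a'-x)=a'-a$ has class $[c'-c]$.
So \eqref{eq:sum} gives
\[
\la[x-a],[x-a']\ra=\la[c'-c],[x-a']-[x-a]\ra-\la[x-a],[-1]\ra.
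\]
The right-hand side is the sum of a function of $a$ and a function of $a'$.
Therefore
\[
\la[x-a]-[x-c],\,[x-a']-[x-c']\ra=0,
\]
which is the first claim.

If $B_1,\ldots,B_r\subseteq V$ are pairwise orthogonal and the pairing is non-zero on each of them, then $B_i\not\subseteq B_1+\ldots+B_{i-1}$ for every $i$, so that $r\leq\dim V$.
The second claim now follows from Lemma~\ref{lem:isotropic}.
\end{proof}

\begin{prop}\label{prop:R}
The set $I$ is an ideal of $R$, and $R$ is the intersection of finitely many non-trivial valuation rings of $E$.
\end{prop}

\begin{proof}
Let $0\neq\epsilon\in I$.
Then $\epsilon\notin F$, and $B(1/\epsilon)=V$ by \eqref{eq:BV}.
By Lemma~\ref{lem:orth} one has $B(1/(\epsilon+1))=0$, and thus $1/(1+\epsilon)\in R$.
Hence $\epsilon'=-\epsilon/(1+\epsilon)$ lies in $I$, and the same argument gives $1+\epsilon=1/(1+\epsilon')\in R$.
So $I\subseteq R$.
Therefore $I$ is a non-zero proper ideal of $R$, and $R$ is not a field.

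Let $\mathfrak p$ be a maximal ideal of $R$, and let $x\in E\smallsetminus F$.
By Lemma~\ref{lem:orth} there is $c\in F$ such that $y=1/(x-c)\in R$.
If $y\notin\mathfrak p$, then $x=c+1/y\in R_{\mathfrak p}$.
If $y\in\mathfrak p$, then $1/x=y/(1+cy)\in R_{\mathfrak p}$.
Hence $R_{\mathfrak p}$ is a valuation ring of $E$, and it is non-trivial as $\mathfrak p\neq0$.

Suppose that $R$ has distinct maximal ideals $\mathfrak p_0,\ldots,\mathfrak p_r$, with $r=\dim V\geq1$.
Pick distinct $c_0,\ldots,c_r\in F$, and $x\in R$ with $x\equiv c_i\bmod\mathfrak p_i$ for all $i$.
Then $x\notin F$, and $1/(x-c_i)\notin R$ for all $i$, contradicting Lemma~\ref{lem:orth}.
So the intersection $R=\bigcap_{\mathfrak p}R_{\mathfrak p}$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symbols}]
We argue by induction on the rank, the case $s=0$ being trivial.
Let $\tau_1,\ldots,\tau_r$ be the distinct topologies induced on $E$ by the valuation rings of Proposition~\ref{prop:R}, and let $\calO_i\supseteq R$ be one of these rings which induces $\tau_i$.
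Since $\epsilon R\subseteq I$ for $0\neq\epsilon\in I$, there are non-zero proper ideals $\mathfrak a_i$ of $\calO_i$ with $\bigcap_i\mathfrak a_i\subseteq I$.
The subgroups $U_i=1+\mathfrak a_i$ of $E^\times$ then satisfy $\bigcap_iU_i\subseteq T_E$.
By the approximation theorem for independent valuations (cf. \cite[Thm.~2.4.1]{ep}), the map $E^\times\to\prod_iE^\times/U_i$ is surjective.
So there are homomorphisms $\chi_i\colon E^\times\to V$, with $\chi_i(U_i)=0$, such that
\[
[x]=\chi_1(x)+\ldots+\chi_r(x)\qquad\text{for all }x\in E^\times.
\]
Let $V_i$ be the image of $\chi_i$.

Given $x_1,\ldots,x_r\in E\smallsetminus\{0,1\}$, approximation provides $x$ such that $x\in x_iU_i$ and $1-x\in(1-x_i)U_i$ for all $i$.
Hence
\begin{equation}\label{eq:indep}
\Big\la\sum_i\chi_i(x_i),\ \sum_i\chi_i(1-x_i)\Big\ra=0.
\end{equation}
For every $\alpha\in V_i$, the pair $(\chi_i(x_i),\chi_i(1-x_i))$ can be made equal to $(\alpha,0)$: take $x_i=ay^p$ with $\chi_i(a)=\alpha$ and $y\neq0$ sufficiently $\tau_i$-close to 0.
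Replacing $x_i$ with $1-x_i$, it can also be made equal to $(0,\alpha)$.
Thus \eqref{eq:indep} shows that $V_i$ is orthogonal to $V_j$ for $i\neq j$, and that each $s_i(x,y)=\la\chi_i(x),\chi_i(y)\ra$ is a symbol on $E$.
Consequently $V=V_1\oplus\ldots\oplus V_r$, by non-degeneracy, and $s$ is the sum of the restrictions of the $s_i$ to $F$.
If at least two of the $V_i$ are non-zero, these restrictions have smaller rank than $s$, and we conclude by induction.

Otherwise we may assume that $[x]=\chi_1(x)$ for all $x$, so that $T_E$ is $\tau_1$-open.
It remains to descend $\tau_1$ to $F$.
As $I\cdot I\subseteq I$, saturation yields a finite set $C\subseteq F$, containing 1, such that $1+xy\in T_E$ for all $x,y\in N_C$.
For $y\in N_C$, $\epsilon\in I$ and $c\in F$ one then has $1+c\epsilon y\in T_E$; hence $N_C\subseteq R\subseteq\calO_1$.
On the other hand, $N_C$ is a $\tau_1$-neighbourhood of 0.
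So the sets $aN_C$, $a\in E^\times$, form a basis of neighbourhoods of 0 for the V-topology $\tau_1$.

The assertion that the sets $aN_C$ form a basis of neighbourhoods of 0 for a V-topology is first-order, with parameters in $C$: in the axioms, one replaces each quantifier over neighbourhoods with a quantifier over $a$ (cf. \cite{pz}).
Therefore the sets $a(N_C\cap F)$, $a\in F^\times$, define a V-topology on $F$.
The subgroup $T$ is open in this topology, since it contains $1+(N_C\cap F)$.
\end{proof}

\begin{cor}\label{cor:hasse}
Let $F$ be a field of finite transcendence degree, with $\mu_p\subseteq F$ and $e(F)<\infty$.
Then the map $H^2(F,\F_p)\to\prod_vH^2(F_v,\F_p)$ is injective.
\end{cor}

\begin{proof}
Every non-trivial valuation of $F$ has finite rank, and so it has a coarsening of rank one, which induces the same topology.
Hence every V-topology of $F$ comes from a place.

Let $\lambda$ be a linear form on $H^2(F,\F_p)$.
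By \eqref{eq:MS} it corresponds to a symbol $s$, of rank at most $e(F)$.
By Theorem~\ref{thm:symbols} one has $s=\sum_is_i$, where the radical $T_i$ of $s_i$ has finite index and is open for a place $v_i$.
The continuous homomorphism from $F^\times$ to the finite group $F^\times/T_i$ extends continuously to $F_{v_i}^\times$.
So $s_i$ extends to $F_{v_i}$, and the extension is a symbol by density.
By \eqref{eq:MS} it defines a linear form $\lambda_i$ on $H^2(F_{v_i},\F_p)$, and $\lambda=\sum_i\lambda_i\circ\res_{v_i}$.
Thus every $\lambda$ vanishes on the kernel of the map in the statement.
\end{proof}


\section{The local-global principle}
\label{sec:lg}

We now apply Lemma~\ref{lem:approx} and Corollary~\ref{cor:hasse} to the open subgroups of $G_K$.
Used together, they pass from trivial coefficients to arbitrary ones.

\begin{thm}\label{thm:lg}
Let $K$ be a field of finite transcendence degree with $b_1(K)<\infty$, and let $M$ be a $G_K$-module.
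For $n\geq1$, restriction gives a map
\[
\rho^n_M\colon H^n(K,M)\longrightarrow\bigoplus_vH^n(K_v,M),
\]
which is surjective for $n=1$ and bijective for $n\geq2$.
\end{thm}

\begin{proof}
At first we regard $\rho^n_M$ as a map to the direct product.
Call a finite module $M$ {\sl good} if $H^1(K_v,M)$ and $H^2(K_v,M)$ vanish for almost all $v$, the map $\rho^1_M$ is surjective, and the map $\rho^2_M$ is injective.

Direct summands of good modules are good.
So are extensions.
Indeed, let $0\to M'\to M\to M''\to0$ be exact, with $M'$ and $M''$ good.
The vanishing condition for $M$ is clear.
Compare the exact sequence
\[
H^1(M')\to H^1(M)\to H^1(M'')\to H^2(M')\to H^2(M)\to H^2(M'')
\]
for $G_K$ with the product of the corresponding sequences for the groups $G_{K_v}$.
The comparison maps are surjective at the first and third terms, and injective at the fourth and sixth.
By the two four-lemmas, $\rho^1_M$ is surjective and $\rho^2_M$ is injective.

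Let $L/K$ be finite and separable with $\mu_p\subseteq L$, and let $M=\Ind_{G_L}^{G_K}\F_p$.
By Shapiro's lemma and Mackey's formula, $\rho^n_M$ is the map
\[
H^n(L,\F_p)\longrightarrow\prod_wH^n(L_w,\F_p),
\]
where $w$ runs through the places of $L$.
One has $e(L)<\infty$ by Lemma~\ref{lem:b1}.
So $M$ is good, by Lemma~\ref{lem:approx}, by \eqref{eq:MS} for the fields $L_w$, and by Corollary~\ref{cor:hasse}.

Now let $M$ be any finite module.
Choose a finite Galois extension $K'/K$, containing $\mu_p$, such that $G_{K'}$ acts trivially on $M$.
Let $L$ be the fixed field of a Sylow $p$-subgroup of $\Gal(K'/K)$.
Then $\mu_p\subseteq L$, and all composition factors of $M$ as a $G_L$-module are trivial.
Hence $\Ind_{G_L}^{G_K}M$ is an iterated extension of copies of $\Ind_{G_L}^{G_K}\F_p$.
It has $M$ as a direct summand, because $p\nmid[L:K]$.
Therefore $M$ is good.

An arbitrary module $M$ is the direct limit of its finite submodules.
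So $\rho^1_M$ and $\rho^2_M$ take values in the direct sums, the former is onto the direct sum, and the latter is injective.
Finally, put $M_0=M$, and let $M_{i+1}$ be the cokernel of the embedding of $M_i$ in the module of continuous maps $G_K\to M_i$.
This last module is acyclic for every closed subgroup of $G_K$ (cf. \cite[Ch.~I, \S~3]{nsw}).
For $n\geq2$, dimension shifting thus identifies $\rho^n_M$ both with $\rho^1_{M_{n-1}}$ and with $\rho^2_{M_{n-2}}$, and the theorem follows.
\end{proof}


\section{Local modules and global modules}
\label{sec:modules}

Theorem~\ref{thm:lg} bounds $H^1(K_v,N)$ only if $N$ is the restriction of a $G_K$-module.
This is not enough for an induction, as the modules $H^j(J,M)$ in the proof of Proposition~\ref{prop:local} need not be of this kind.
The results of this section remove the difficulty.
We use that an \'etale morphism of $K_v$-varieties induces a local homeomorphism on $K_v$-points.

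\begin{lem}\label{lem:points}
Let $v$ be a place of a field $K$, let $Y$ be a smooth geometrically irreducible affine curve over $K$, and let $\Omega\subseteq Y(K_v)$ be open and non-empty.
There is $g\geq0$ with the following property.
For arbitrarily large integers $n$, there is a closed subscheme $Z\subseteq Y$, finite \'etale over $K$ of degree at most $n$, such that $Z(K_v)\cap\Omega$ has at least $n-2g$ elements.
\end{lem}

\begin{proof}
Let $\bar Y$ be a projective closure of $Y$.
It is geometrically integral; let $g$ be its arithmetic genus.
Let $\calL$ be a line bundle on $\bar Y$ of degree $n>2g$.
Such degrees can be arbitrarily large.
By Riemann-Roch, $H=H^0(\bar Y,\calL)$ has dimension at least $n+1-g$ over $K$.

As $Y$ is smooth, $\Omega$ is infinite.
Choose $n-g$ distinct points of $\Omega$, and a non-zero section $\sigma\in H\otimes_KK_v$ vanishing at all of them.
The zero divisor of $\sigma$ on the integral curve $\bar Y_{K_v}$ has degree $n$.
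So at least $n-2g$ of the chosen points are simple zeros of $\sigma$.

Regard $H$ as an affine space.
The projection to $H$ of the incidence scheme $\{(y,\sigma')\in Y\times H\mid\sigma'(y)=0\}$ is \'etale exactly at the pairs for which $y$ is a simple zero of $\sigma'$.
Hence every section sufficiently close to $\sigma$ has at least $n-2g$ simple zeros in $\Omega$.
As $K$ is dense in $K_v$, there is such a section $\sigma'\neq0$ in $H$.
Its zero scheme has degree $n$ over $K$.
Let $Z$ consist of those points of this scheme which lie in $Y$ and at which it is \'etale over $K$.
Then $Z(K_v)$ contains all simple zeros of $\sigma'$ in $\Omega$.
\end{proof}

\begin{prop}\label{prop:extend}
Let $v$ be a place of a field $K$, let $N\neq0$ be a finite $G_{K_v}$-module, and let $\eta>0$.
There are a finite $G_K$-module $M$ and an integer $r\geq1$ such that $N^r$ is a direct summand of the restriction of $M$ to $G_{K_v}$, and
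\[
\dim M\leq(1+\eta)\,r\dim N.
\]
\end{prop}

\begin{proof}
Put $\Delta=\GL(N)$ and $q=|\Delta|$, and let $\phi\colon G_{K_v}\to\Delta$ be the given action.
Let $\Delta$ permute the coordinates of $\dbA^q_K$ through the regular representation.
It acts freely on the open subset $W$ where the coordinates are pairwise distinct.
The quotient $X=W/\Delta$ is smooth, affine and geometrically irreducible.
The $\Delta$-torsor $W\to X$ and the $\Delta$-module $N$ define a locally constant \'etale sheaf $\calN$ on $X$, of rank $\dim N$.

Let $W^\phi\to X_{K_v}$ be the twist of this torsor by $\phi$, and let $\Omega_0\subseteq X(K_v)$ be the image of $W^\phi(K_v)$.
The set $\Omega_0$ is open, and the stalk of $\calN$ at each point of $\Omega_0$ is isomorphic to $N$ as a $G_{K_v}$-module.
By Hilbert 90 for $\GL_q$, the variety $W^\phi$ is a dense open subset of an affine space over $K_v$.
So $\Omega_0$ is Zariski dense (this is the usual construction of a versal torsor, cf. \cite[Part~I, \S~5]{gms}).

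Choose a dense affine open subset $X_0\subseteq X$ with an \'etale $K$-morphism $f\colon X_0\to\dbA^q$.
Then $f(\Omega_0\cap X_0(K_v))$ is a non-empty open subset of $K_v^q$.
By Bertini's irreducibility theorem (cf. \cite[Thm.~6.3 and Cor.~6.7]{jouanolou}), the preimage under $f$ of the line through $a$ with direction $b$ is geometrically irreducible for all $(a,b)$ in a dense Zariski open subset of $\dbA^{2q}$.
A non-empty open subset of $K_v^{2q}$ is Zariski dense, and $K$ is dense in $K_v$.
Hence one may choose such a pair $(a,b)$ in $K^{2q}$ with $a\in f(\Omega_0\cap X_0(K_v))$.
The preimage $Y$ of this line is a smooth geometrically irreducible affine curve over $K$, and $\Omega=\Omega_0\cap Y(K_v)$ is open and non-empty.

Let $g$, $n$ and $Z$ be as in Lemma~\ref{lem:points}, with $n$ so large that $r=n-2g$ satisfies $n\leq(1+\eta)r$.
Let $M$ be the direct image of $\calN\vert_Z$ on $\mathrm{Spec}(K)$, that is,
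\[
M=\bigoplus_{z\in Z(K_s)}\calN_z,
\]
where $G_K$ permutes the summands according to its action on $Z(K_s)$.
Then $\dim M\leq n\dim N$.
Each point $z$ of $Z(K_v)\cap\Omega$ is fixed by $G_{K_v}$, so $\calN_z$ is a direct summand of $M$ as a $G_{K_v}$-module, and it is isomorphic to $N$.
There are at least $r$ such points.
\end{proof}

\begin{cor}\label{cor:b1}
Let $K$ be a field of finite transcendence degree with $b_1(K)<\infty$.
Then $b_1(K_v)\leq b_1(K)$ for every place $v$ of $K$.
\end{cor}

\begin{proof}
Given $N$ and $\eta$, let $M$ and $r$ be as in Proposition~\ref{prop:extend}.
By Theorem~\ref{thm:lg}, the map $H^1(K,M)\to H^1(K_v,M)$ is surjective.
Therefore
\[
r\dim H^1(K_v,N)\leq\dim H^1(K,M)\leq b_1(K)(1+\eta)\,r\dim N.
\]
Now divide by $r$ and let $\eta$ tend to 0.
\end{proof}


\section{Finitely generated absolute Galois groups}
\label{sec:fg}

Comparing coefficients, one sees that the next result is a reformulation of Theorem~\ref{thm:intro2}.

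\begin{thm}\label{thm:series}
Let $K$ be a field with $b_1(K)\leq\delta<\infty$, and put $u=(1-t)^{-1}$.
Then
\begin{equation}\label{eq:series}
P_K(t)\preceq(1+\delta t)\,u^{e(K)}.
\end{equation}
If $p$ is odd or $K$ is not formally real, the same holds with $u=1+t$.
\end{thm}

\begin{proof}
We treat the two choices of $u$ together; in both cases $1+t\preceq u$.
The inequality is obvious in degrees 0 and 1.

Assume first that $K$ has finite transcendence degree.
Let $\kappa(K)$ be this degree if $\chr(K)>0$, and this degree plus 1 if $\chr(K)=0$.
If $k$ is the residue field of a non-archimedean place of $K$, then $\kappa(k)<\kappa(K)$ by the dimension inequality (cf. \cite[Thm.~3.4.3]{ep}).
We argue by induction on $\kappa(K)$; if $\kappa(K)=0$ there are no places, and the argument below needs no inductive hypothesis.
Note that if $K$ is not formally real, then neither are its completions, nor, by the Baer-Krull theorem, its residue fields.

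Let $v$ be a place of $K$.
We claim that
\begin{equation}\label{eq:localseries}
\sum_{n\geq2}b_n(K_v)t^n\preceq(1+\delta t)\left(u^{e(K_v)}-1\right).
\end{equation}
By Corollary~\ref{cor:b1} one has $b_1(K_v)\leq\delta$, so Proposition~\ref{prop:local} applies to $K_v$.
If $v$ is archimedean, the left-hand side vanishes unless $K_v=\R$ and $p=2$; in that case $u=(1-t)^{-1}$ and $e(K_v)=1$, and the claim holds.
If the residue characteristic is $p$, the claim holds because $t^2\preceq u^e-1$ for $e\geq2$.
In the remaining case the residue field $k$ has characteristic different from $p$, and $b_1(k)\leq\delta$.
By the inductive hypothesis,
\[
P_{K_v}(t)\preceq(1+t)^mP_k(t)\preceq(1+\delta t)\,u^{m+e(k)}=(1+\delta t)\,u^{e(K_v)}.
\]
Since $1+\delta t$ has no terms of degree at least 2, this proves \eqref{eq:localseries}.

By Lemma~\ref{lem:approx} one has $\sum_ve(K_v)\leq e(K)$.
As $u-1$ has non-negative coefficients,
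\[
\sum_v\left(u^{e(K_v)}-1\right)\preceq\prod_vu^{e(K_v)}-1\preceq u^{e(K)}-1.
\]
By Theorem~\ref{thm:lg}, $b_n(K)\leq\sum_vb_n(K_v)$ for $n\geq2$.
Summing \eqref{eq:localseries} over all places, one obtains \eqref{eq:series}.

Now let $K$ be arbitrary.
It is the directed union of the fields $K_i$, where $K_i$ runs through the relative algebraic closures in $K$ of the finitely generated subfields.
The restriction maps $G_K\to G_{K_i}$ are surjective, and $G_K=\varprojlim G_{K_i}$.
By the injectivity of inflation, $b_1(K_i)\leq\delta$ and $e(K_i)\leq e(K)$.
If $K$ is not formally real, the same is true of $K_i$ for large $i$.
A finite $G_K$-module $M$ is a $G_{K_i}$-module for large $i$, and $H^n(K,M)=\varinjlim H^n(K_i,M)$.
The bound obtained for $K_i$ does not depend on the transcendence degree, and so it passes to the limit.
\end{proof}

To return to presentations we need two facts about a profinite group $G$, which underlie Lubotzky's criterion (cf. \cite{lubotzky}; the first one is Nakayama's lemma combined with Wedderburn's theorem).
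Put $\Lambda=\hat\Z[\![G]\!]$, and let $r\geq1$ be an integer.
\begin{itemize}
\item[(a)] A profinite $\Lambda$-module $A$ is generated by $r$ elements if, and only if, one has $\dim\Hom_\Lambda(A,M)\leq r\dim M$ for every prime $p$ and every finite simple $G$-module $M$ over $\F_p$.
\item[(b)] Let $G=S/Q$, with $S$ a finitely generated free profinite group.
If the $\Lambda$-module $Q^{\mathrm{ab}}$ is generated by $r$ elements, then $Q$ is generated by $r$ elements as a closed normal subgroup of $S$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Put $G=G_K$, and for $n\geq1$ put
\[
C_n=\binom{d+n-1}{n}+d\binom{d+n-2}{n-1}.
\]
For every prime $p$ and every finite $G$-module $M$ over $\F_p$ one has
\begin{equation}\label{eq:Cn}
\dim H^n(G,M)\leq C_n\dim M.
\end{equation}
Indeed, this is clear for $n=1$.
If $p\neq\chr(K)$, it follows from Theorem~\ref{thm:series}, because $e(K)\leq b_1(K)\leq d$ by Lemma~\ref{lem:b1}.
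If $p=\chr(K)$, then $\cd_p(G)\leq1$ (cf. \cite[Ch.~II, \S~2.2]{serre}).

(i) Write $G=S/Q$, with $S$ free profinite of rank $d$.
The exact sequence
\[
H^1(S,M)\longrightarrow\Hom_\Lambda(Q^{\mathrm{ab}},M)\longrightarrow H^2(G,M)
\]
shows that the middle term has dimension at most $(d+C_2)\dim M$.
By (a) and (b), $Q$ is normally generated by $d+C_2=3d(d+1)/2$ elements.

(ii) Put $A_0=\hat\Z$.
If $A_{n-1}$ is generated by $r$ elements, let $A_n$ be the kernel of an epimorphism $\Lambda^r\to A_{n-1}$.
One has an exact sequence
\[
M^r\longrightarrow\Hom_\Lambda(A_n,M)\longrightarrow\mathrm{Ext}^1_\Lambda(A_{n-1},M)\simeq H^n(G,M).
\]
By \eqref{eq:Cn} and (a), $A_n$ is generated by $r+C_n$ elements.
This constructs the required resolution step by step.

(iii) Let $p\neq\chr(K)$.
By Theorem~\ref{thm:series} with $u=1+t$, one has $H^n(G,M)=0$ for all $n>d+1$ and all finite $G$-modules $M$ over $\F_p$.
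Hence $\cd_p(G)\leq d+1$ for every prime $p$.
\end{proof}

\begin{exam}\label{ex:sharp}\rm
\begin{itemize}
\item[(a)] The field $\dbC(\!(X_1)\!)\cdots(\!(X_d)\!)$ has absolute Galois group $\hat\Z^d$, and $\dim H^2(\hat\Z^d,\F_p)=\binom d2$.
So at least $\binom d2$ relations are needed.
\item[(b)] Let $d\geq2$, and let $\tilde A$ be the universal Frattini cover of the alternating group of degree $\max(5,p)$.
It is projective, perfect and generated by two elements, and $\tilde A\simeq G_k$ for some field $k\supseteq\dbC$ (cf. \cite[Ch.~22--23]{fj}).
Let $K$ be the field of Hahn series over $k$ with value group $\Z_{(p)}^d$, ordered lexicographically.
Then $G_K\simeq\Z_p^d\times\tilde A$.
The two factors have no common non-trivial quotient, so $G_K$ is generated by $d$ elements.
It contains $\Z_p^{d+1}$, and hence $\cd(G_K)=d+1$.
Thus the pro-$p$ bound $\cd\leq d$ does not extend to profinite groups.
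\end{itemize}
\end{exam}

We end with two questions which our method leaves open.

\begin{rem}\rm
\begin{itemize}
\item[(i)] Let $G_K$ be generated by $d$ elements, and let $v$ be a place of $K$.
Is $G_{K_v}$ generated by $d$ elements, or even a retract of $G_K$?
Corollary~\ref{cor:b1} is a cohomological substitute for such a statement.
\item[(ii)] Sections~\ref{sec:symbols} and \ref{sec:modules} use the field, and not only its Galois group.
Let $G$ be a finitely generated profinite group which satisfies, for every prime, the formal version of Hilbert 90 on all its open subgroups, as the 1-smooth groups of \cite{cq:smooth} do.
Is $G$ finitely presented?
\end{itemize}
\end{rem}


\begin{thebibliography}{99}

\bibitem{aej} J.K.~Arason, R.~Elman and B.~Jacob, {\it Rigid elements, valuations, and realization of Witt rings}, J. Algebra {\bf 110} (1987), 449--467.

\bibitem{bs} V.~Bergelson and D.B.~Shapiro, {\it Multiplicative subgroups of finite index in a ring}, Proc. Amer. Math. Soc. {\bf 116} (1992), 885--896.

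\bibitem{bt} F.~Bogomolov and Yu.~Tschinkel, {\it Commuting elements in Galois groups of function fields}, in: Motives, Polylogarithms and Hodge Theory, Part I, Int. Press, 2002, 75--120.

\bibitem{efrat:hens} I.~Efrat, {\it Finitely generated pro-$p$ Galois groups of ($p$-)Henselian fields}, J. Pure Appl. Algebra {\bf 138} (1999), 215--228.

\bibitem{efrat:survey} I.~Efrat, {\it The Elementary Type Conjecture for maximal pro-$p$ Galois groups}, arXiv:2509.10168.

\bibitem{ep} A.J.~Engler and A.~Prestel, {\it Valued Fields}, Springer, 2005.

\bibitem{fj} M.D.~Fried and M.~Jarden, {\it Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem{gms} S.~Garibaldi, A.~Merkurjev and J-P.~Serre, {\it Cohomological Invariants in Galois Cohomology}, Amer. Math. Soc., 2003.

\bibitem{jw} U.~Jannsen and K.~Wingberg, {\it Die Struktur der absoluten Galoisgruppe $\mathfrak p$-adischer Zahlk\"orper}, Invent. Math. {\bf 70} (1982), 71--98.

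\bibitem{jarden} M.~Jarden, {\it Infinite Galois theory}, in: Handbook of Algebra, Vol.~1, North-Holland, 1996, 269--319.

\bibitem{johnson} W.~Johnson, {\it Dp-finite fields III: inflators and directories}, preprint, 2019.

\bibitem{jouanolou} J.-P.~Jouanolou, {\it Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem{koe} J.~Koenigsmann, {\it From $p$-rigid elements to valuations (with a Galois-characterization of $p$-adic fields)}, J. Reine Angew. Math. {\bf 465} (1995), 165--182.

\bibitem{ks} J.~Koenigsmann and K.~Strommen, {\it Recovering $p$-adic valuations from pro-$p$ Galois groups}, arXiv:1506.05956.

\bibitem{lubotzky} A.~Lubotzky, {\it Pro-finite presentations}, J. Algebra {\bf 242} (2001), 672--690.

\bibitem{ms} A.S.~Merkurjev and A.A.~Suslin, {\it $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1011--1046.

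\bibitem{mtt} J.~Min\'a\v c, N.D.~T\^an and N.X.~Tho, {\it Classification of Galois Demushkin groups of rank 3}, arXiv:2612.12368.

\bibitem{mb} L.~Moret-Bailly, {\it Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 22} (1989), 181--194.

\bibitem{nsw} J.~Neukirch, A.~Schmidt and K.~Wingberg, {\it Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{pz} A.~Prestel and M.~Ziegler, {\it Model theoretic methods in the theory of topological fields}, J. Reine Angew. Math. {\bf 299/300} (1978), 318--341.

\bibitem{cq:bk} C.~Quadrelli, {\it Bloch-Kato pro-$p$ groups and locally powerful groups}, Forum Math. {\bf 26} (2014), 793--814.

\bibitem{cq:smooth} C.~Quadrelli, {\it 1-smooth pro-$p$ groups and Bloch-Kato pro-$p$ groups}, Homology Homotopy Appl. {\bf 24} (2022), no.~2, 53--67.

\bibitem{serre} J-P.~Serre, {\it Galois Cohomology}, Springer, 1997.

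\bibitem{turnwald} G.~Turnwald, {\it Multiplicative subgroups of finite index in a division ring}, Proc. Amer. Math. Soc. {\bf 120} (1994), 377--381.

\end{thebibliography}

\end{document}
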